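\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Failure of soliton resolution]{The failure of soliton resolution for the one dimensional, mass-critical NLS above the ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dodson proved that a non-scattering solution to the quintic NLS on the line, with mass slightly above that of the ground state, converges weakly to the ground state along a sequence of times, modulo symmetries. We prove that this cannot be upgraded to soliton resolution, even along a sequence of times and even for $H^1$ data. As a consequence, the mass concentrated by a rough finite time blowup solution is not quantized. We also prove a uniform version of Dodson's theorem.
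\end{abstract}
\maketitle

\section{Introduction}
We study the focusing, mass-critical nonlinear Schr\"odinger equation on the line,
\begin{equation}\label{nls}
iu_t+u_{xx}+|u|^4u=0.
\end{equation}
It is locally well-posed in $L^2$ and in $H^1$ \cite{CW}, and it conserves the mass $M(u)=\int|u|^2dx$. Scaling, translation, phase rotation and Galilean boosts act on the data through the group of unitary maps
\begin{equation}\label{group}
gf(x)=\lambda^{1/2}e^{i\gamma}e^{ix\xi}f(\lambda x+x_0).
\end{equation}

\begin{definition}
A solution with lifespan $(T^-,T^+)$ scatters forward in time if $T^+=\infty$ and $e^{-it\partial_{xx}}u(t)$ converges in $L^2$ as $t\to\infty$. Equivalently, its $L^6_{t,x}$ norm is finite near $T^+$.
\end{definition}

The ground state $Q=3^{1/4}\cosh(2x)^{-1/2}$ solves $Q''+Q^5=Q$ and gives the non-scattering solution $e^{it}Q$. Every solution with $M(u)<M(Q)$ scatters \cite{D15}. At and just above this threshold, Dodson \cite{D21} removed the symmetry assumption from a theorem of Fan \cite{Fan}.

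\begin{theorem}[\cite{D21}]\label{t1}
There is $\alpha>0$ such that if $\|Q\|_{L^2}\le\|u\|_{L^2}\le\|Q\|_{L^2}+\alpha$ and $u$ does not scatter forward in time, then $g_nu(t_n)\rightharpoonup Q$ in $L^2$ for some $t_n\nearrow T^+$ and some $g_n$ of the form \eqref{group}.
\end{theorem}

When $M(u)=M(Q)$ the convergence is strong, and it was later shown in \cite{D24} that $u$ is then a soliton or a pseudoconformal image of one. For $M(Q)<M(u)<2M(Q)$ there is room for only one soliton, and the soliton resolution conjecture predicts that the mass lost in the weak limit is a free wave:
\begin{equation}\label{res}
\|u(t)-g(t)Q-e^{it\partial_{xx}}v\|_{L^2}\to0\quad\text{as }t\nearrow T^+,\qquad\text{for some }v\in L^2.
\end{equation}
Merle and Rapha\"el \cite{MRq} proved \eqref{res} for $H^1$ solutions of mass close to $M(Q)$ that blow up in finite time. Such solutions concentrate exactly the mass $M(Q)$. For arbitrary mass, Kwak and Kwon \cite{KK} excluded blowup at the self-similar rate in $L^2$, and Zhang \cite{Z} showed that an $H^1$ finite time blowup solution concentrates at finitely many points, each with mass at least $M(Q)$.

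In this paper we disprove \eqref{res}. Throughout, $\beta=\frac1{20}$.

\begin{theorem}\label{t2}
Let $\mu,\nu>0$. There are $t_*>0$, a solution $u\in C([t_*,\infty);H^1)$ to \eqref{nls}, real functions $\gamma$, $X$, and $u_+\in H^1$ with $\|u_+\|_{H^1}<\nu$, such that
\begin{equation}\label{dec}
\|u(t)-e^{i\gamma(t)}Q(\cdot-X(t))-z(t)-e^{it\partial_{xx}}u_+\|_{H^1}\to0\qquad\text{as }t\to\infty.
\end{equation}
Here $|X(t)|\lesssim t^{1-\beta}$, the function $z(t)$ is supported in $|x|\lesssim t^{1-\beta}$, and
\[
M(z(t))\to\mu,\qquad\|z(t)\|_{L^\infty}+\|z_x(t)\|_{L^2}\to0.
\]
\end{theorem}

\begin{theorem}\label{t3}
The solution constructed for Theorem \ref{t2} has mass $M(Q)+\mu+M(u_+)$, and
\begin{equation}\label{fail}
\liminf_{t\to\infty}M(u(t)-e^{it\partial_{xx}}v)\ge M(Q)+\mu\qquad\text{for every }v\in L^2.
\end{equation}
Moreover, there is a solution $\tilde u$ of the same mass, lying in $H^s$ for $0\le s<\frac1{40}$, that blows up at time $0$ with
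\[
|\tilde u(t)|^2dx\rightharpoonup(M(Q)+\mu)\delta_0+\tfrac12|\hat u_+(x/2)|^2dx\qquad\text{as }t\nearrow0.
\]
Neither $u$ nor $\tilde u$ satisfies \eqref{res} along any sequence of times.
\end{theorem}

For small $\mu$ and $\nu$ both solutions satisfy the hypotheses of Theorem \ref{t1}. Since \eqref{fail} only involves the mass, allowing pseudoconformal images of $Q$ in \eqref{res} does not help. The choice of times in Theorem \ref{t1} can nevertheless be improved: they recur with bounded gaps, uniformly in the solution. Decrease $\alpha$ so that $(\|Q\|_{L^2}+\alpha)^2<2M(Q)$.

\begin{theorem}\label{t4}
For every weakly open set $U\subset L^2$ containing $Q$ there is $C(U)<\infty$ with the following property. If $u$ solves \eqref{nls} on a compact interval $I$, $\|u\|_{L^2}\le\|Q\|_{L^2}+\alpha$, and $\|u\|_{L^6(I\times\R)}\ge C(U)$, then $gu(t)\in U$ for some $t\in I$ and some $g$ of the form \eqref{group}.
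\end{theorem}

Theorem \ref{t4} is deduced from Theorem \ref{t1} by compactness. We do not decide whether the weak convergence holds along all times, or for large mass.

Theorem \ref{t2} rests on the fact that a soliton reflects slow waves almost perfectly. If it accelerates at the rate $t^{-1-\beta}$, it can overtake and reflect the same wave $z$ infinitely often, with summable losses. We supply the acceleration by a faster wave train of amplitude $t^{-(1+\beta)/2}$, which has finite mass. Three more trains, in resonance with each other, keep the soliton from collapsing or spreading.

\begin{remark}
A slowly spreading term such as $z$ is called a weakly localized part by Liu and Soffer \cite{LS}; see \cite{So} for the problem of its existence. Chen, Holmer and Shen \cite{CHS} used weak radiation to make a stationary core of the energy-critical wave equation change shape indefinitely, and they announce a counterexample to fixed-profile resolution for an NLS. Here the core does converge to a fixed profile, and the obstruction is mass that belongs neither to the core nor to a free wave. Solving backward from $t=\infty$ near $Q$ goes back to Bourgain and Wang \cite{BW}.
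\end{remark}

\section{A preliminary reduction}
Write $(f,h)=\mathrm{Re}\int f\bar h$ and $\Lambda=\frac12+y\partial_y$. Given a smooth path $X(t)$, let
\[
y=x-X(t),\qquad\gamma'=1+\tfrac14X'^2,\qquad\vartheta=\gamma+\tfrac12X'y,\qquad u=e^{i\vartheta}(Q(y)+\e(t,y)).
\]
Expand $i|Q+\e|^4(Q+\e)=iQ^5+\cV\e+N(\e)$, where $\cV\e=iQ^4(3\e+2\bar\e)$ and $N=N_2+\dots+N_5$, with $N_l$ homogeneous of degree $l$. Then \eqref{nls} becomes
\begin{equation}\label{eps}
\e_t=\cL\e+\cN,\qquad\cN=N(\e)-\tfrac i2X''y(Q+\e),\qquad\cL=i(\partial_y^2-1)+\cV.
\end{equation}
For $\e=\e_1+i\e_2$ we have $\cL\e=L_-\e_2-iL_+\e_1$, where $L_+=-\partial_y^2+1-5Q^4$ and $L_-=-\partial_y^2+1-Q^4$. The free operator $\partial_t-i\partial_{xx}$ becomes
\[
\cD=\partial_t-i(\partial_y^2-1)+\tfrac i2X''y.
\]

Let $\varrho$ be the even, decaying solution to $L_+\varrho=y^2Q$. Let $m_0(\e),\dots,m_5(\e)$ be the inner products of $\e$ with
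\begin{equation}\label{test}
Q,\quad i\Lambda Q,\quad y^2Q,\quad i\varrho,\quad iQ',\quad yQ.
\end{equation}
We use three published results.

\smallskip
(A) (Weinstein \cite{W}.) The generalized kernel of $\cL$ is spanned by $iQ$, $\Lambda Q$, $iy^2Q$, $\varrho$, $Q'$, $iyQ$. It has a basis $e_0,\dots,e_5$ dual to the $m_j$. The projections $P_d=\sum m_j(\cdot)e_j$ and $P_c=1-P_d$ commute with $\cL$. If $P_d\e=0$, then $(L_+\e_1,\e_1)+(L_-\e_2,\e_2)\sim\|\e\|_{H^1}^2$.

\smallskip
(B) (Merle and Rapha\"el \cite{MR}, the spectral property in one dimension.) If $v=v_1+iv_2\in H^1$, $v_1\perp Q,\Lambda Q,yQ$, and $v_2\perp\Lambda Q,\Lambda^2Q,Q'$, then
\[
\mathcal H(v):=\int|v'|^2+yQ^3Q'(10v_1^2+2v_2^2)\gtrsim\int|v'|^2+e^{-2|y|}|v|^2.
\]

(C) (Krieger and Schlag \cite{KS1}, \cite[Section 2]{KS2}, following \cite{BP}.) With $\vec\e=(\e,\bar\e)$, write $\e_t=\cL\e$ as $i\vec\e_t=H\vec\e$. Here $H=H_0+V$, $H_0=\sigma_3(1-\partial_y^2)$, $\sigma_3=\mathrm{diag}(1,-1)$, and $\sigma_3H$ is self-adjoint. The spectrum of $H$ is $(-\infty,-1]\cup\{0\}\cup[1,\infty)$. Fix smooth cutoffs $\chi_+(y)=\chi_-(-y)$, with $\chi_+=0$ for $y\le1$ and $\chi_+=1$ for $y\ge2$. For $k\ge0$ there are solutions $\phi_k=(\phi_k^1,\phi_k^2)$ to $H\phi_k=(1+k^2)\phi_k$ of the form
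\[
\phi_k=\big[\chi_-(e^{iky}+R(k)e^{-iky})+\chi_+S(k)e^{iky}\big](1,0)+\phi_k^{loc}.
\]
They are smooth in $(k,y)$, and all derivatives of $\phi_k^{loc}$ are $O(e^{-\gamma_0|y|})$, locally uniformly in $k$, for some $\gamma_0>0$. Moreover,
\[
|R|^2+|S|^2=1,\qquad R(0)=-1,\qquad S(0)=0,\qquad\phi_0=0.
\]
As $k\to\infty$, $\phi_k-(e^{iky},0)\to0$ uniformly and $\phi_k^2\to0$ in $L^2$. Put
\[
\Phi_k[c]=c\phi_k^1+\overline{c\phi_k^2},\qquad c\in\mathbb C.
\]
Then $\Phi_k[ce^{-i(1+k^2)t}]$ solves $\e_t=\cL\e$, and $P_d\Phi_k[c]=0$. These functions are complete: a Schwartz function orthogonal to all $\Phi_k[c](\pm y)$ lies in the real span of \eqref{test}.

\smallskip
Fix $0<\sigma<\min(\gamma_0,\frac1{40})$, and let $H_\pm$ be the spaces with norms $\|f\|_\pm=\|e^{\pm\sigma\jb y}f\|_{H^1}$. With $f_j=m_j(\cN)$, the $P_d$ part of \eqref{eps} reads
\begin{equation}\label{ode}
\begin{gathered}
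m_0'=f_0,\quad m_1'=2m_0+f_1,\quad m_2'=-4m_1+f_2,\quad m_3'=-m_2+f_3,\\
m_4'=f_4,\quad m_5'=-2m_4+f_5.
\end{gathered}
\end{equation}
We first remove the quadratic part of $f_0$. The comparison of spectral projections with $\sigma_3$ used for this is due to Buslaev and Perelman \cite{BP2}. A related cancellation appears in \cite{KS2}.

\begin{lemma}\label{lB}
There is a bounded, symmetric, real bilinear form $B$ on $e^{|y|/4}L^2$ such that
\[
2B(\e,\cL\e)=(\e,\cV\e)\quad(\e\in H^1),\qquad B(\Phi_k[c],h)=(\overline{c\phi_k^2},h).
\]
It remains bounded if one argument is replaced by its derivative.
\end{lemma}
\begin{proof}
Let $\mathrm{Re}\,z=\frac12$ and $R_0=(H_0-z)^{-1}$. By its explicit kernel, $R_0$ has norm $O(|z|^{-1})$ on $e^{\pm|y|/4}L^2$, and $\partial_yR_0$ has norm $O(|z|^{-1/2})$. Also,
\[
(H-z)^{-1}-R_0=-R_0\big(V-V(H-z)^{-1}V\big)R_0.
\]
Hence, as a strong principal value on $L^2$,
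\[
\Sigma:=\frac1{2\pi i}\int_{\frac12-i\infty}^{\frac12+i\infty}(H-z)^{-1}dz=\tfrac12\sigma_3+\Sigma_1,
\]
where $\Sigma_1$ and $\partial_y\Sigma_1$ map $e^{|y|/4}L^2$ to $e^{-|y|/4}L^2$. The operator $\sigma_3\Sigma$ is self-adjoint and $\Sigma$ commutes with $H$. Set $B(f,h)=-\frac12\mathrm{Re}\jb{\sigma_3\Sigma_1\vec f,\vec h}$. Then $\jb{\sigma_3\Sigma\vec\e,\vec\e}=\|\e\|_{L^2}^2-2B(\e,\e)$ is conserved by $e^{t\cL}$, which is the first identity.

On smooth superpositions of the $\phi_k$ we have $\Sigma=\frac12$. By continuity, $\Sigma_1\phi_k=(0,\phi_k^2)$. Likewise $\Sigma_1(\bar\phi_k^2,\bar\phi_k^1)=(-\bar\phi_k^2,0)$. This gives the second identity.
\end{proof}

Let $\delta=m_0+B(\e,\e)$. Along \eqref{eps},
\begin{equation}\label{C}
\delta'=\cC:=(\cN,Q)+(\e,\cV\e)+2B(\e,\cN).
\end{equation}
The identity $(Q+\e,i|Q+\e|^4(Q+\e))=0$ gives $(Q,N_2)=-(\e,\cV\e)$ and $(Q,N_3)=-(\e,N_2)$. Assign weight $1$ to $\e$ and weight $2$ to $X''$. Then $f_j$, $B(\e,\e)$ and $\cC$ are continuous polynomials in $(\e,X'')\in H_-\times\R$. The terms of $f_j$ and $B$ have weight at least $2$, and those of $\cC$ have weight at least $3$. The weight $3$ part of $\cC$ is $X''$ times a linear form, plus
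\[
\cC_3(\e)=2B(\e,N_2(\e))-(\e,N_2(\e)).
\]
Eliminating $m_1,m_2,m_4$ reduces \eqref{ode} to three scalar equations,
\begin{equation}\label{three}
m_5''=-2f_4+f_5',\qquad m_3'''=8\delta-8B(\e,\e)+4f_1-f_2'+f_3'',\qquad\delta'=\cC.
\end{equation}
We will choose the radiation so that their right hand sides contain no low frequencies in time. They can then be integrated without loss of decay.

\section{The linearized equation}
The first lemma is a local decay estimate that tolerates acceleration. The virial identity is localized as in \cite{KMM}.

\begin{lemma}\label{llin}
Suppose $\int_T^\infty|X''|dt$ is small, $F\in L^2_tH_+$, and $G\in L^1_tH^1$. There is a unique $\rho\in C([T,\infty);H^1)$ with $P_d\rho=0$, $\|\rho(t)\|_{H^1}\to0$, and
\begin{equation}\label{rho}
\rho_t=\cL\rho+P_c(-\tfrac i2X''y\rho+F+G).
\end{equation}
On every $[T',\infty)\subset[T,\infty)$ it satisfies $\|\rho\|_{L^\infty H^1}+\|\rho\|_{L^2H_-}\lesssim\|F\|_{L^2H_+}+\|G\|_{L^1H^1}$.
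\end{lemma}
\begin{proof}
The equation is a perturbation of $\cD\rho=0$ by a source and by operators bounded on $H^1$. So it is well-posed, and it preserves $P_d\rho=0$. It suffices to prove the estimate on $[T',T'']$ with $\|\rho(T'')\|_{H^1}$ added on the right, since the solutions vanishing at $T''$ then converge as $T''\to\infty$. By density we may compute with Schwartz functions. Put
\[
\mathcal R=|X''|\|\rho\|_{H^1}^2+\|\rho\|_-\|F\|_++\|\rho\|_{H^1}\|G\|_{H^1}.
\]
The time derivative of the quadratic form in (A) is $O(\mathcal R)$.

Choose $\alpha_1,\alpha_2\in\R$ so that $\tilde\rho=\rho+\alpha_1\Lambda Q+i\alpha_2Q$ satisfies $\tilde\rho_1\perp\Lambda Q$ and $\tilde\rho_2\perp\Lambda^2Q$. This is possible since $(Q,\Lambda^2Q)=-\|\Lambda Q\|_{L^2}^2$. Then $\tilde\rho$ satisfies all the conditions in (B). As $(\Lambda Q,y^2Q)$ and $(Q,\varrho)$ are nonzero, $\alpha_1$ and $\alpha_2$ are multiples of $m_2(\tilde\rho)$ and $m_3(\tilde\rho)$. For large $A$ let
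\[
\zeta=e^{-\jb y/A},\quad\varphi=\int_0^y\zeta^2,\quad D=\varphi\partial_y+\tfrac12\varphi',\quad v=\zeta\tilde\rho,\quad\|v\|_*^2=\int|v'|^2+\jb y^{-3}|v|^2.
\]
We differentiate $I=(\tilde\rho_1,D\tilde\rho_2)$, using
\[
\tilde\rho_t=\cL\tilde\rho+\alpha_1'\Lambda Q+i(\alpha_2'-2\alpha_1)Q+P_c(-\tfrac i2X''y\rho+F+G).
\]
After integration by parts, the first term contributes
\[
\int|v'|^2+\tfrac12(\log\zeta)''|v|^2+\frac{\varphi}{\zeta^2}Q^3Q'(10v_1^2+2v_2^2)=\mathcal H(v)+O(A^{-1}\|v\|_*^2).
\]
The next two terms would contribute zero if $D$ were $\Lambda$, so they contribute $O(A^{-1}\|v\|_*^2+\mathcal R)$. The last term contributes $O_A(\mathcal R)$.

The function $v$ satisfies the conditions in (B) up to $O(A^{-1}\|v\|_*)$, and the right hand side of (B) controls $\|v\|_*^2$. Fixing $A\ge2/\sigma$ large, we get $I'\ge c\|\rho\|_-^2-C\mathcal R$, while $|I|\lesssim\|\rho\|_{H^1}^2$. Together with (A) this gives
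\[
\|\rho\|_{L^\infty H^1}^2+\|\rho\|_{L^2H_-}^2\lesssim\|\rho(T'')\|_{H^1}^2+\int\mathcal R\,dt,
\]
and the estimate follows from the Cauchy--Schwarz inequality.
\end{proof}

Next we compute the mean forces that waves exert on the soliton. Let $F_1(k)$ and $F_2(k)$ be the coefficients of $|c|^2$ in
\[
m_4(N_2(\e))\quad\text{and}\quad m_1(N_2(\e))-2B(\e,\e),\qquad\e=\Phi_k[c].
\]
Since $\phi_0=0$, each is $k^2$ times a smooth function. For $\Phi_k[c](-y)$ the coefficients are $-F_1$ and $F_2$. Let $\frac12K(k_1,k_2,k_3)$ be the coefficient of $c_1c_2\bar c_3$ in $\cC_3(\sum_{j=1}^3\Phi_{k_j}[c_j])$.

\begin{lemma}\label{lfreq}
We have $F_1(k)=-2k^2|R(k)|^2$. There are $k_1^*,\dots,k_4^*>0$ such that, with $\Omega_0=1$ and $\Omega_j=1+k_j^{*2}$:
\begin{enumerate}
\item the numbers $\Omega_0,\dots,\Omega_4$ are distinct, and $\Omega_i+\Omega_j=\Omega_l$ exactly when $\{i,j\}=\{1,2\}$ and $l=3$;
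\item $F_1(k_4^*)$, $F_1(k_1^*)F_2(k_4^*)-F_1(k_4^*)F_2(k_1^*)$ and $K^*=K(k_1^*,k_2^*,k_3^*)$ are nonzero.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $N_2=iQ^3(3\e^2+6|\e|^2+\bar\e^2)=i\nabla\mathcal P$, where
\[
\mathcal P(\e)=\tfrac16\int Q^3(\e^3+9\e^2\bar\e+9\e\bar\e^2+\bar\e^3).
\]
Let $p=\phi_k^1+\phi_k^2$, $q=\phi_k^1-\phi_k^2$ and $\Omega=1+k^2$. Then $L_+p=\Omega q$, $L_-q=\Omega p$, and $4F_1=\int(Q^4)'(5|p|^2+|q|^2)$. The integrand is the derivative of
\[
|p'|^2+|q'|^2-(1-5Q^4)|p|^2-(1-Q^4)|q|^2+2\Omega\,\mathrm{Re}(p\bar q).
\]
This tends to $4k^2|S|^2$ at $+\infty$ and to $4k^2(1+|R|^2)$ at $-\infty$, which gives the formula for $F_1$. By (C) and Lemma \ref{lB}, as $k\to\infty$,
\[
F_1(k)\to6\int Q^3Q'=0,\qquad F_2(k)\to6\int Q^3\Lambda Q=\tfrac32\int Q^4.
\]

Lemma \ref{lB} also gives
\[
\cC_3\Big(\sum\Phi_{k_j}[c_j]\Big)=\frac d{d\tau}\Big|_{\tau=0}\mathcal P\Big(\sum\Phi_{k_j}[e^{i\tau}c_j]\Big).
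\]
Fix $k_2$ and let $k_1\to\infty$ with $k_3^2=k_1^2+k_2^2+1$. Then $k_3-k_1\to0$, and so
\[
K\to6i\int Q^3(\phi_{k_2}^1+\phi_{k_2}^2).
\]
Since $Q^3$ is not in the span of \eqref{test}, this limit is nonzero on a nonempty open set of $k_2$.

Choose $k_4^*\in(0,1)$ with $R(k_4^*)\ne0$. Then choose $k_2^*$ in that open set so that $1,\Omega_2,\Omega_4$ are distinct and none is a sum of two of them, repetitions allowed. Finally take $k_1^*$ large and set $\Omega_3=\Omega_1+\Omega_2$.
\end{proof}

\section{The approximate solution}
We first find a path that reflects a family of rays infinitely often, without focusing them. Let $p=1-\beta$. For a small closed interval $J$ centered at $1$, let $J_n=2^nJ$. For $s\in J_n$ set
\[
s^*=2^{n+2}-2s\in J_{n+1},\qquad v(s)=\frac{X(s^*)-X(s)}{s^*-s}.
\]

\begin{lemma}\label{lpath}
There are $J$ and a smooth $X$ on $(0,\infty)$ with $X(2t)=2^pX(t)$ and $X''>0$, such that $v'<0$ and $v(s)+v(s^*)=2X'(s^*)$ on every $J_n$.
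\end{lemma}
\begin{proof}
By scaling, the last identity amounts to
\[
2X'(s)=v(s)+2^{1-p}v(2-s),\qquad v(s)=\frac{2^pX(2-s)-X(s)}{4-3s},\qquad s\in J.
\]
Picard iteration gives a smooth solution with $X(1)=-1$. Put $v_+=v(1)=1-2^p$ and $d=\frac12(1-2^{1-p})v_+>0$. Direct computation gives
\[
X'(1)=v_+-d,\qquad2^{p-1}X'(1)=v_++2^{p-1}d,\qquad v'(1)=v_+d<0,\qquad X''(1)=d^2>0.
\]
Define $X$ on $2J$ by scaling. Then $X'(1)<X(2)-X(1)<X'(2)$. So, for small $J$, the gap between $J$ and $2J$ can be filled in smoothly with $X''>0$. Extend by scaling.
\end{proof}

Fix this path. Let $t_0=2^{n_0}$ be large; implicit constants will not depend on $t_0$. Set
\[
a(t)=t^{-(1+\beta)/2},\qquad\text{so that}\qquad X''\sim a^2,\qquad|X'|\sim t^{-\beta}.
\]
Write $f\in\mathcal S(b)$ if $|f^{(l)}(t)|\lesssim_lt^{-l}b(t)$ for all $l$. Fix $\theta\in\mathcal S(1)$ with $\theta=0$ for $t\le t_0$ and $\theta=1$ for $t\ge2t_0$.

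\subsection*{Frequencies and amplitudes}
On $J_n$ put $k_0=\frac12(v-X')$, and extend it to a smooth positive function with $k_0(2t)=2^{-\beta}k_0(t)$. Put
\[
k_j(t)=k_j^*+C_0t^{-\beta}\quad(j=1,2,4),\qquad k_3^2=k_1^2+k_2^2+1,
\]
with $C_0$ so large that $k_j'\le-X''$ for $1\le j\le4$ and $t\ge t_0/4$. Choose phases with
\[
\Theta_j'=1+k_j^2,\qquad\Theta_3=\Theta_1+\Theta_2-\arg K^*.
\]

The trapped wave has amplitude $c_0=(2k_0)^{-1/2}b_0$, where $b_0$ is supported in $\bigcup_{n\ge n_0-1}J_n$. On $J_{n_0-1}$ let $b_0(s)=t_0^{-1/2}\underline b(2s/t_0)$, where $\underline b\ne0$ is smooth and supported in the interior of $J$. Then set
\begin{equation}\label{rec}
b_0(s^*)=2^{-1/2}e^{i\alpha_n}R(k_0(s))b_0(s),\qquad s\in J_n,
\end{equation}
with real constants $\alpha_n$ fixed below. Since $R(k_0)+1\in\mathcal S(t^{-\beta})$ and $\sum2^{-n\beta}<\infty$, we have $b_0\in\mathcal S(t^{-1/2})$. For the same reason $\int_{J_n}|b_0|^2$ decreases to $1-O(t_0^{-\beta})$ times its initial value. Multiply $\underline b$ by a constant so that this limit is $\mu$. Note that $k_0c_0\in\mathcal S(a)$.

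Let $c_1=c_2=\epsilon_0a$, and define $c_4>0$, $\delta_*$ and $c_3$, in this order, by
\begin{equation}\label{bal}
\begin{gathered}
\tfrac14M(Q)X''-F_1(k_0)|c_0|^2+\sum_{j=1,2,4}F_1(k_j)c_j^2=0,\\
2\delta_*+\sum_{j=0,1,2,4}F_2(k_j)|c_j|^2=0,\qquad|K^*|c_1c_2c_3=\delta_*'.
\end{gathered}
\end{equation}
These relations balance the mean forces in \eqref{three}, because $m_4(-\frac i2X''yQ)=\frac14M(Q)X''$. Since $F_1\le0$ and $F_1(k_4^*)<0$, a small fixed $\epsilon_0$ gives
\[
c_4\sim a,\qquad c_4\in\mathcal S(a),\qquad\delta_*\in\mathcal S(a^2),\qquad c_3\in\mathcal S(t^{-1}).
\]

Write $\Phi^j=\Phi_{k_j(t)}$ for $1\le j\le4$, and $\Phi^0[c](y)=\Phi_{k_0(t)}[c](-y)$. Near the soliton we want the radiation to be
\[
w^\flat=\sum_{j=0}^4\Phi^j[c_je^{-i\Theta_j}].
\]
As $\phi_0=0$, the coefficient of each $e^{\pm i\Theta_j}$ lies in $\mathcal S(a)$, with values in $H_-$.

\subsection*{Beams}
We extend $w^\flat$ to the line by geometric optics. Given $j$, a velocity $V=X'\pm2k_j$ and a density $b$, define rays and a beam $\cA e^{i\Psi}$ by
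\[
x(t,s)=X(s)+V(s)(t-s),\qquad\cA=\frac{b(s)}{|\partial_sx|^{1/2}},\qquad\Psi=\gamma(s)-\Theta_j(s)+\tfrac14V(s)^2(t-s).
\]
Where $\partial_sx=\mp2k_j+V'(s)(t-s)$ does not vanish, $\cA$ and $\Psi$ are functions of $(t,x)$. They satisfy $\Psi_x=V/2$, $\Psi_t=-V^2/4$ and $\cA_t+2\Psi_x\cA_x+\Psi_{xx}\cA=0$. Therefore
\begin{equation}\label{wkb}
(\partial_t-i\partial_{xx})(\cA e^{i\Psi})=-i\cA_{xx}e^{i\Psi}.
\end{equation}
Let $b_j(s)=\theta(4s)(2k_j)^{1/2}c_j$ for $1\le j\le4$. For $t\ge t_0$ we use the following beams.
\[
\begin{array}{l|c|c|c|c}
&V&b&\text{times}&\text{side}\\\hline
j\ge1,\ \text{incident}&X'+2k_j&b_j&t\le s&y\le0\\
j\ge1,\ \text{reflected}&X'-2k_j&R(k_j)b_j&t\ge s&y\le0\\
j\ge1,\ \text{transmitted}&X'+2k_j&S(k_j)b_j&t\ge s&y\ge0\\
j=0,\ s\in J_n,\ \text{trapped}&X'+2k_0&R(k_0)b_0&s\le t\le s^*&y\ge0\\
j=0,\ s\in J_n,\ \text{transmitted}&X'-2k_0&S(k_0)b_0&t\ge s&y\le0
\end{array}
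\]
The trapped rays are chords of the convex path. By Lemma \ref{lpath}, they return to it at time $s^*$ with velocity $(X'-2k_0)(s^*)$. By \eqref{rec}, the trapped beam from $J_n$, reparametrized by $s^*$, is the beam with velocity $X'-2k_0$ and density $b_0$ on $J_{n+1}$. Indeed the two phases have the same gradient, and we choose $\alpha_n$ to match the constants. So this beam is also the incident wave at the next reflection.

Let $w$ be the sum of the functions $\chi_\pm(y)e^{-i\vartheta}\cA e^{i\Psi}$ over all these beams, with the sign given by the side, plus the part of $w^\flat$ that comes from $\phi_k^{loc}$.

\begin{lemma}\label{lw}
For $t\ge t_0$ we have $\|w\|_{H^1}\lesssim1$ and $\|w\|_{L^\infty}\lesssim t^{-p/2}$. Moreover $(\cD-\cV)w=E_1+E_2$, where
\[
\|w-w^\flat\|_-+\|E_1\|_+\lesssim t^{-5/4},\qquad\|E_2\|_{H^1}\lesssim t^{-2p}.
\]
\end{lemma}
\begin{proof}
In the first row of the table, $|V'|(s-t)\lesssim t_0^{-\beta}$, so $|\partial_sx|\sim1$. In the other rows, the conditions $k_j'\le-X''$ and $v'<0$ give the two terms of $\partial_sx$ the same sign. Also $|V'|\sim s^{-1-\beta}$, so
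\[
|\partial_sx|=2k_j+|V'|(t-s)\gtrsim ts^{-1-\beta}.
\]
In every case $s|\partial_sx|\gtrsim t^p$ and $|\partial_s^{l+1}x|\lesssim s^{-l}|\partial_sx|$. Hence, if $b\in\mathcal S(\bar b)$,
\begin{equation}\label{amp}
|\partial_x^l\cA|\lesssim_lt^{-lp}\,\bar b(s)|\partial_sx|^{-1/2},\qquad|\Psi_{xx}|\lesssim t^{-1}.
\end{equation}
We may take $\bar b=a$ in the first three rows, $\bar b=s^{-1/2}$ in the fourth, and $\bar b=s^{-1/2-\beta}$ in the fifth. At most two trapped beams are present at any time, and the bounds for the fifth row sum geometrically in $n$. Since $dx=|\partial_sx|ds$, we obtain the bounds on $w$. We also obtain the bound on the sum $E_2$ of the errors \eqref{wkb}.

By \eqref{amp}, on its own side each $e^{-i\vartheta}\cA e^{i\Psi}$ differs from the corresponding plane wave in $w^\flat$ by $O(t^{-3p/2}\jb y^2)$. The same holds for two $y$ derivatives. This bounds $w-w^\flat$.

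The remaining error $E_1$ consists of commutators with $\chi_\pm$, terms containing $\cV$, and terms containing $\phi^{loc}_k$. All of these decay exponentially. By the equation for $\phi_k$, they cancel if the beams are replaced by the plane waves and $c_j'$, $k_j'$, $X''$ are set to zero. Thus $\|E_1\|_+\lesssim t^{-3p/2}\le t^{-5/4}$.
\end{proof}

\section{Proof of Theorem \ref{t2}}
Let $Y$ be the space of continuous functions on $[t_0,\infty)$, extended by zero to $\R$, with norm
\[
\|f\|_Y=\sup_{T\ge t_0}T^{1/2+\beta}\|f\|_{(L^2\cap L^\infty)[T,\infty)}.
\]
Write $Y_-$ for its $H_-$ valued version. We have $\|a^2\|_Y\lesssim1$, and
\begin{equation}\label{Y}
|f|\le t^{-\beta/2}a\|f\|_Y,\qquad\int_T^\infty|f|\lesssim T^{-\beta}\|f\|_Y.
\end{equation}
Convolution with a measure $\kappa$ has norm $\lesssim\int(1+|\tau|/t_0)^3d|\kappa|(\tau)$ on each of $Y$, $aY$ and $a^2Y$.

Let $\eta>0$ be small. In particular, require $10\eta$ to be smaller than all the nonzero numbers $|\Omega_i-\Omega_j|$ and $|\Omega_i+\Omega_j-\Omega_l|$. We choose $\eta$ first and then $t_0\ge1/\eta$. Constants depend on $\eta$ only where indicated, and $o(1)$ refers to $t_0\to\infty$ with $\eta$ fixed.

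Let $\chi\in C_c^\infty(-3,3)$ be even and equal to $1$ on $[-2,2]$. Let $\Pi$ and $\Pi_1$ be the Fourier multipliers in time with symbols $\chi(2\omega/\eta)$ and $\chi(\omega/\eta)$. Then $\Pi\Pi_1=\Pi$, and $\Pi\partial_t^l$ has norm $O(\eta^l)$ on the three spaces above.

\subsection*{Correcting the amplitudes}
For $j\in\{1,3,4\}$, define a solution to $\psi_\tau=\cL\psi$ by
\[
\psi_j(\tau)[c]=\frac1{2\pi}\int\chi(\omega/\eta)\,\Phi_{\sqrt{k_j^{*2}+\omega}}\big[ce^{-i(\Omega_j+\omega)\tau}\big]d\omega.
\]
Let $\cG(t,s)$ be the change, at time $t$, from the frame of the tangent line to $X$ at $s$ to the frame of $X$. Explicitly, with $\ell=X(t)-X(s)-X'(s)(t-s)$,
\[
\cG(t,s)f(y)=e^{i[\gamma(s)+\gamma'(s)(t-s)-\gamma(t)+\frac12X'(s)(y+\ell)-\frac12X'(t)y]}f(y+\ell).
\]
Then $\cD(\cG\psi_j(t-s))=\cG\cV\psi_j(t-s)$. For real $h=(h_1,h_3,h_4)\in Y^3$, put
\[
W=\sum_j\int_{t_0}^\infty\cG(t,s)\psi_j(t-s)\big[h_j(s)e^{-i\Theta_j(s)}\big]ds,\qquad W^\flat=\sum_j\Phi^j\big[(\Pi_1h_j)e^{-i\Theta_j}\big].
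\]

\begin{lemma}\label{lW}
Let $E_3=(\cD-\cV)W$ and $\|h\|_Y\le1$. Then
\[
\|W\|_{H^1}\lesssim_\eta t_0^{-\beta},\quad\|W\|_{L^\infty}\lesssim_\eta t^{-1/2},\quad\int_T^\infty\|E_3\|_{H^1}\lesssim_\eta T^{-1},\quad\|W-W^\flat\|_{Y_-}\lesssim\eta+o(1).
\]
\end{lemma}
\begin{proof}
Let $|c|=1$. By (C), Plancherel's theorem and stationary phase, $\|\psi_j\|_{H^2}\lesssim_\eta1$ and $\|\psi_j\|_{L^\infty}\lesssim_\eta\jb\tau^{-1/2}$. The first two bounds follow from \eqref{Y}, using the Cauchy--Schwarz inequality where $|s-t|\le t/2$.

The wave numbers in $\psi_j$ stay away from zero. Hence $\psi_j$ and its derivatives are $O_{\eta,N}(\jb\tau^{-N})$ in a cone $|y|\le v_0|\tau|$, and $\cV\psi_j$ is a Schwartz function of $(\tau,y)$. Now $|\ell|\le\frac12v_0|t-s|$ and $|\ell|\lesssim t^{-1}\jb{t-s}^3$, and the phase in $\cG$ is $O(t^{-1}\jb{t-s}^3\jb y)$. Therefore
\[
\|(\cG-1)\psi_j(t-s)\|_-+\|(\cG-1)\cV\psi_j(t-s)\|_{H^1}\lesssim_{\eta,N}t^{-1}\jb{t-s}^{-N}.
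\]
This bounds $E_3$, whose integrand is $(\cG\cV-\cV\cG)\psi_j$.

For the last bound, replace $\cG$ by $1$, and $\Theta_j(s)$ by $\Theta_j(t)-\Omega_j(t-s)$. Both changes cost $o(1)$ in $Y_-$. Next replace $\sqrt{k_j^{*2}+\omega}$ by $k_j^*$. The error is dominated in $H_-$ by the convolution of $|h|$ with $C\eta^2\jb{\eta\tau}^{-10}$, so it is $O(\eta)$ in $Y_-$. What remains is $\sum_j\Phi_{k_j^*}[(\Pi_1h_j)e^{-i\Theta_j}]$, which is $W^\flat+o(1)$.
\end{proof}

\subsection*{The fixed point problem}
The unknowns are $h\in Y^3$, $m\in Y^6$, and $\rho\in C([t_0,\infty);H^1)$ with $P_d\rho=0$ and finite norm
\[
\|\rho\|_Z=\sup_{T\ge t_0}T^{1/2+\beta}\big(\|\rho\|_{L^\infty([T,\infty);H^1)}+\|\rho\|_{L^2([T,\infty);H_-)}\big).
\]
They determine
\begin{equation}\label{ans}
\e=P_c(w+W)+\rho+\sum m_je_j=:w^\flat+W^\flat+r.
\end{equation}
We work in a ball whose radius does not depend on $t_0$. By \eqref{Y} and Lemmas \ref{lw} and \ref{lW}, for large $t_0$,
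\begin{equation}\label{size}
\|\e\|_-\lesssim a,\qquad\|\e\|_{L^\infty}\lesssim t^{-p/2},\qquad\|\e\|_{H^1}\lesssim1.
\end{equation}
The remainder $r$ is affine in the unknowns, and it is $o(1)$ in $Y_-$ when they vanish. Writing $\Delta$ for differences,
\begin{equation}\label{r}
\|\Delta r\|_{Y_-}\lesssim\|\Delta\rho\|_Z+\|\Delta m\|_Y+(\eta+o(1))\|\Delta h\|_Y.
\end{equation}

We define a map $(\rho,m,h)\mapsto(\hat\rho,\hat m,\hat h)$. Let $\hat\rho$ be the solution to \eqref{rho} with
\[
F=(N_2+N_3+N_4)(\e)-E_1-\tfrac i2X''y\Big(\sum m_je_j-P_d(w+W)\Big),\qquad G=N_5(\e)-E_2-E_3.
\]
Since $P_c(iyQ)=0$, the equation $\hat\rho=\rho$ is the $P_c$ part of \eqref{eps}. Guided by \eqref{three}, define distributions on $\R$ by
\begin{align*}
\cF_1&=\theta f_4-\tfrac12(\theta f_5)',\\
\cF_2&=\theta\big(f_1-2B(\e,\e)+2\delta_*\big)-\tfrac14(\theta f_2)'+\tfrac14(\theta f_3)'',\\
\cF_3&=\theta(\cC-\delta_*').
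\end{align*}
Define the matrix $\mathbf M(t)$ by
\[
(\mathbf Mh)_i=2F_i(k_1)c_1h_1+2F_i(k_4)c_4h_4\quad(i=1,2),\qquad(\mathbf Mh)_3=|K^*|c_1c_2h_3.
\]
By Lemma \ref{lfreq}, $\mathrm{diag}(a,a,a^2)^{-1}\mathbf M$ and its inverse are bounded. Put $d=\cF-\theta\mathbf Mh$ and $\mathcal J_l=\partial_t^{-l}(1-\Pi)$. On $[t_0,\infty)$ set
\begin{equation}\label{map}
\begin{gathered}
\hat h=-\mathbf M^{-1}\Pi d,\qquad\hat m_0=\delta_*+\mathcal J_1d_3-B(\e,\e),\\
\hat m_5=-2\mathcal J_2d_1,\qquad\hat m_4=\tfrac12(\theta f_5-\hat m_5'),\\
\hat m_3=4\mathcal J_3d_2+8\mathcal J_4d_3,\qquad\hat m_2=\theta f_3-\hat m_3',\qquad\hat m_1=\tfrac14(\theta f_2-\hat m_2').
\end{gathered}
\end{equation}

\begin{lemma}\label{lfix}
The image of the origin has norm $O_\eta(1)$. On any fixed ball, $\hat\rho$ and $\hat m$ have Lipschitz constant $o(1)$, and
\[
\|\Delta\hat h\|_Y\le C_1(\|\Delta\rho\|_Z+\|\Delta m\|_Y)+(C_1\eta+o(1))\|\Delta h\|_Y
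\]
for large $t_0$. Here $C_1\ge1$ depends neither on $\eta$ nor on the ball.
\end{lemma}
\begin{proof}
By \eqref{size}, $\|F\|_+\lesssim a^2$, and each term of $\Delta F$ gains a factor $a$. Also $\|N_5(\e)\|_{H^1}\lesssim t^{-2p}$. The same bound, times the norm of the difference of the unknowns, holds for $\Delta N_5$. Since $2p-1>\frac12+\beta$, Lemma \ref{llin} gives the claims for $\hat\rho$.

Each $\hat m_j$ is a sum of convolutions of $\theta f_i$, $\theta\cC$, $\theta\mathbf Mh$, $\theta\delta_*'$, and of $B(\e,\e)$ and $\delta_*$ with or without the factor $\theta$. The kernels are finite measures with rapid decay. For $\hat m_1$ this uses that the derivatives of $f_3$ combine to a multiple of $\Pi(\theta f_3)'$. Each of the listed functions is $O(1)$ in $Y$ and has Lipschitz constant $o(1)$. This gives the claims for $\hat m$.

It remains to estimate $\Pi d_i$ in $a^{q-1}Y$, where $q=2$ for $i=1,2$ and $q=3$ for $i=3$. All sizes below refer to that norm. Insert \eqref{ans} into the polynomials that make up $\cF_i$, whose terms have weight at least $q$.

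Terms of weight greater than $q$ are $O(1)$ and have Lipschitz constant $o(1)$. By \eqref{Y}, terms of weight $q$ that are at least quadratic in $W^\flat+r$ have size and Lipschitz constant $o(1)$. Terms of weight $q$ that are linear in $r$ and free of $W^\flat$ are $O(\|r\|_{Y_-})$, and \eqref{r} applies to them.

The other terms have weight $q$ and are of the form
\[
be^{i\Gamma},\quad b\in\mathcal S(a^q),\qquad\text{or}\qquad be^{i\Gamma}\Pi_1h_j,\quad b\in\mathcal S(a^{q-1}).
\]
Here $b$ includes the factor $\theta$, and $\Gamma$ is a signed sum of at most three of the $\Theta_j$. Consider the convolution that defines $\Pi\partial_t^l(be^{i\Gamma}f)(t)$, where $b\in\mathcal S(a^n)$. Replacing $b$ by $b(t)$, and $\Gamma$ by its tangent line at $t$, changes it by
\begin{equation}\label{freeze}
O_\eta\big(t^{-1}a^n\,(\jb\cdot^{-10}*|f|)(t)\big).
\end{equation}
For both kinds of terms this is $o(1)$. By Lemma \ref{lfreq}, either $\Gamma$ is constant or $|\Gamma'|\ge5\eta$. In the second case the frozen expression vanishes, because of the supports of the symbols of $\Pi$ and $\Pi_1$. So only constant phases remain.

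The terms with constant phase that do not contain $h$ cancel by \eqref{bal}, apart from three errors. These are $O(c_3^2)$ in $\cF_1$ and $\cF_2$, $O(a^2/t)$ from the differentiated terms, and $O(t^{-\beta}a^2/t)$ in $\cF_3$ from $K-K^*$. Each is pointwise $O(a^{q+1})$, so it has size $O(1)$.

Among the terms with constant phase that contain $h$, the differentiated ones are $O(\eta\|h\|_Y)$, since $\Pi\partial_t$ has norm $O(\eta)$. The others add up to $\theta\mathbf M\Pi_1h+o(1)\|h\|_Y$, because $c_3=o(a)$. Their contribution to $\Pi d$, together with that of $-\theta\mathbf Mh$, is therefore $\Pi\theta\mathbf M(\Pi_1-1)h+o(1)\|h\|_Y$. This is $o(1)\|h\|_Y$, by \eqref{freeze} and $\Pi(\Pi_1-1)=0$.
\end{proof}

Fix $\eta$ with $C_1\eta\le\frac14$, and use the norm $\|h\|_Y+4C_1(\|\rho\|_Z+\|m\|_Y)$. Take the ball whose radius is twice the bound for the image of the origin. For large $t_0$ the map is a $\frac12$-contraction of this ball, so it has a fixed point.

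At the fixed point, $\cF=(1-\Pi)d$ for $t>t_*:=2t_0$. Differentiating \eqref{map} then gives the last five equations of \eqref{ode}, together with $\delta'=\cC$ for $\delta=m_0+B(\e,\e)$. The derivative of $\delta$ with respect to $m_0$ is $1+2B(\e,e_0)=1+o(1)$. So $m_0$ is $C^1$ by the implicit function theorem, and
\[
\e_t=\cL\e+\cN+(m_0'-f_0)e_0.
\]
The computation behind \eqref{C} now gives $\delta'=\cC+(m_0'-f_0)(1+2B(\e,e_0))$. Hence $m_0'=f_0$. Thus \eqref{eps} holds, and $u=e^{i\vartheta}(Q+\e)$ solves \eqref{nls} on $[t_*,\infty)$ and is bounded in $H^1$.

\subsection*{Asymptotics}
As $t\to\infty$, we have $X'\to0$, while $\e-w-W$ and the $\phi^{loc}_k$ terms of $w$ tend to zero in $H^1$. Let $z$ be $\chi_+$ times the sum of the trapped beams. It is supported in $|x|\lesssim t^p$, and by \eqref{amp}, $\|z\|_{L^\infty}\lesssim t^{-p/2}$ and $\|z_x\|_{L^2}\lesssim t^{-\beta}$. When two trapped beams are present their velocities differ by $\gtrsim t^{-\beta}$, since $J$ is small. One integration by parts then bounds their inner product by $O(t^{-1+2\beta})$. As $|R(k_0)|\to1$, we get $M(z(t))\to\lim_n\int_{J_n}|b_0|^2=\mu$.

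Split the other beams smoothly at $s\sim L$. The part with $s\gtrsim L$ is $O(L^{-\beta/2})$ in $H^1$, uniformly in time. The part with $s\lesssim L$ eventually leaves $|y|\le2$, and then it scatters in $H^1$ by \eqref{wkb} and \eqref{amp}. Finally, $e^{i\vartheta}W$ solves the free equation with a source in $L^1_tH^1$, since $h\in L^1$ and $\cV\psi_j$ is a Schwartz function. These terms therefore add up to $e^{it\partial_{xx}}u_+$ plus an error that tends to zero in $H^1$, with $\|u_+\|_{H^1}\lesssim t_0^{-\beta/2}$. For large $t_0$ this is less than $\nu$, which proves Theorem \ref{t2}. \qed

\section{Proof of Theorem \ref{t3}}
By density and the dispersive estimate, the mass of any $L^2$ free wave in $|x|\le Ct^{1-\beta}$ tends to zero. By \eqref{dec}, the mass of $u$ in this region tends to $M(Q)+\mu$ if $C$ is large. This proves \eqref{fail} and the formula for $M(u)$.

For $-1/t_*\le t<0$, define the pseudoconformal image
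\[
\tilde u(t,x)=|t|^{-1/2}e^{ix^2/4t}u(1/|t|,x/|t|).
\]
It solves \eqref{nls}, and $|\tilde u(t)|^2dx$ is the image of $|u(1/|t|)|^2dx$ under $x\mapsto|t|x$. The stated limit follows from \eqref{dec} and the large time asymptotics of a free wave. In particular $\liminf_{t\nearrow0}M(\tilde u(t)-v)\ge M(Q)+\mu$ for every $v\in L^2$. Since $M(gQ)=M(Q)$, \eqref{res} fails along every sequence, for $u$ and for $\tilde u$.

For the regularity, let $L$ be large and $t=L^{1/2}$. At this time only the beams and packets with $s\gtrsim L$ reach $|x|\ge L$, up to rapidly decaying tails, and $\|\rho(t)\|_{L^2}\lesssim L^{-1/4}$. Hence $\|u(t)\|_{L^2(|x|\ge L)}\lesssim L^{-\beta/2}$. Let $\chi_L=(\chi_++\chi_-)(x/L)$. Since $u$ is bounded in $H^1$, the function $\|\chi_Lu\|_{L^2}$ is Lipschitz in time with constant $O(1/L)$. So $\|\chi_Lu(t_*)\|_{L^2}\lesssim L^{-\beta/2}$.

Thus $\jb x^su(t_*)\in L^2$ for $s<\beta/2$. By interpolation, multiplication by $e^{ibx^2}$ maps $H^s\cap\jb x^{-s}L^2$ to $H^s$ for $0\le s\le1$. Therefore $\tilde u(-1/t_*)\in H^s$, and this regularity persists on the lifespan. \qed

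\section{Proof of Theorem \ref{t4}}
Suppose that the theorem fails for some $U$. Then there are solutions $u_n$ on $[0,T_n]$, obeying the mass bound, such that $\|u_n\|_{L^6([0,T_n]\times\R)}\to\infty$ and $gu_n(t)\notin U$ for all $g$ and all $t\in[0,T_n]$.

Pass to a subsequence and take a profile decomposition of $u_n(0)$. Let $v^j$ be the nonlinear profiles, and $v_n^j$ their images under the corresponding asymptotically orthogonal symmetries. We use the following standard facts; see \cite{TVZ} and \cite[Section 2]{Fan}. First, $\sum_jM(v^j)\le\limsup M(u_n)$. Second, suppose that every profile that fails to scatter forward is only run, on $[0,\tau_n]$, up to a fixed time inside its lifespan. Then $u_n$ is bounded in $L^6([0,\tau_n]\times\R)$, and $u_n-\sum_{j\le J}v_n^j$ tends to zero in this space as $n\to\infty$ and then $J\to\infty$.

Since the norms of the $u_n$ diverge, some profile, say $v^1$, does not scatter forward. By \cite{D15}, $M(v^1)\ge M(Q)$. All other profiles then have mass less than $M(Q)$, and they scatter. By Theorem \ref{t1}, there are $g$ and a time $\bar t$, as close to $T^+(v^1)$ as we like, with $gv^1(\bar t)\in U$.

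Let $\bar I$ be a small compact interval around $\bar t$, and let $\tau_n$ be the time that corresponds to $\max\bar I$. Then $u_n$ is bounded in $L^6([0,\tau_n]\times\R)$, so $\tau_n<T_n$ for large $n$. Let $\tilde u_n$ be $u_n$ written in the frame of the first profile. By orthogonality, $\tilde u_n\rightharpoonup v^1$ in $L^6(\bar I\times\R)$. By \eqref{nls} and the $L^6$ bound, $t\mapsto(\tilde u_n(t),f)$ is equicontinuous on $\bar I$ for each test function $f$. Hence $\tilde u_n(\bar t)\rightharpoonup v^1(\bar t)$ in $L^2$, and $g\tilde u_n(\bar t)\in U$ for large $n$. But $\tilde u_n(\bar t)=g_nu_n(t_n)$ for some $t_n\in[0,T_n]$ and some $g_n$ of the form \eqref{group}. This is a contradiction. \qed

\end{document}
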